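\documentclass[12pt]{article}
\usepackage{a4wide,amssymb,amsmath,amsthm}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\va}{\mathbf{a}}
\newcommand{\vf}{\mathbf{f}}
\newcommand{\vr}{\mathbf{r}}
\newcommand{\vx}{\mathbf{x}}
\newcommand{\vy}{\mathbf{y}}
\newcommand{\vz}{\mathbf{z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ve}{\varepsilon}
\newcommand{\nv}[1]{\|#1\|_V}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{corl}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

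\begin{document}

\title{The dimension theory of dual Diophantine approximation\\ on arbitrary analytic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Hausdorff dimension of the set of dually well approximable points is determined on every connected real analytic submanifold of $\R^n$, for every analytic inhomogeneous term and every exponent except a single critical one. No non-degeneracy is assumed, and weighted and multiplicative approximation are included. The formula shows that Hausdorff codimension is inherited from the affine hull. In particular, the lower bound of Dickinson and Dodson is exact on every extremal analytic manifold. A zero--full law for Hausdorff measures is obtained for manifolds lying in affine subspaces. Inheritance is shown to fail at the critical exponent, and also for Groshev's convergence criterion. The latter answers a question of Kleinbock in the negative.
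\end{abstract}

{\small
\noindent\emph{Key words and phrases}: Metric Diophantine approximation, degenerate manifolds, Hausdorff dimension, inheritance principle, Groshev type theorem

\medskip

\noindent\emph{AMS Subject classification}: 11J83, 11J20, 11K60, 28A78
}

\section{Introduction}

\subsection{Motivation and main results}

In what follows $|\cdot|$ is the supremum norm and $\|\cdot\|$ is the distance from $\Z$. A \emph{multivariable approximating function} is a function $\Psi:\R^n\to(0,\infty)$ such that $\Psi(\va)\ge\Psi(\mathbf b)$ whenever $|a_i|\le|b_i|$ for all $i$. We call it \emph{doubling} if $\Psi(2\va)/\Psi(\va)$ is bounded away from zero.

Let $\cM$ be a connected real analytic submanifold of $\R^n$ of dimension $m\ge1$, and let $\theta:\cM\to\R$ be analytic. These hypotheses are in force for the whole paper. We study the set
$$
\cW^\theta_\cM(\Psi):=\big\{\vy\in\cM:\ \|\va\cdot\vy+\theta(\vy)\|<\Psi(\va)\text{ for infinitely many }\va\in\Z^n\big\}.
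$$
We write $\cW^\theta_\cM(\psi)$ when $\Psi(\va)=\psi(|\va|)$ with $\psi$ non-increasing, and $\cW^\theta_\cM(\tau)$ when $\psi(t)=\max\{1,t\}^{-\tau}$. The superscript is dropped when $\theta\equiv0$.

The manifold $\cM$ is \emph{non-degenerate} if it lies in no hyperplane. Kleinbock and Margulis \cite{KM} proved that such a manifold is \emph{extremal}, meaning that $\cW_\cM(\tau)$ is null for all $\tau>n$. Groshev type theorems followed in \cite{Be,BKM,BBKM}, and Badziahin, Beresnevich and Velani \cite{BBV} made them inhomogeneous. For Hausdorff dimension, the expected formula is
\begin{equation}\label{BS}
\dim\cW^\theta_\cM(\tau)=m-1+\frac{n+1}{\tau+1}\qquad(\tau\ge n).
\end{equation}
It goes back to Baker and Schmidt \cite{BS}. The lower bound was proved for extremal manifolds and $\theta\equiv0$ by Dickinson and Dodson \cite{DD}, and for non-degenerate manifolds and general $\theta$ in \cite{BBV}. Matching upper bounds were obtained for Veronese curves \cite{Bernik}, planar curves \cite{Baker,Hu1,BHH}, curves with $\tau$ close to $n$ \cite{BBD}, and manifolds satisfying conditions on the Hessian \cite{HSS,HS}.

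Our concern is the general case, in which the affine hull $\cL$ of $\cM$ may be a proper subspace. A theory for such manifolds is called for in \cite[\S1.3]{BBV}. Kleinbock \cite{K1,K2} proved that $\cM$ inherits from $\cL$ the Diophantine exponent of almost every point. He asked whether the finer dividing line between null and full sets is inherited too \cite[\S6]{K1}. Under conditions on the higher Diophantine exponents of $\cL$, Ghosh \cite{Gh} proved a convergence theorem for Lebesgue measure. Under the same conditions Beresnevich, Ganguly, Ghosh and Velani \cite{BGGV} developed the inhomogeneous theory on $\cL$ itself, including the lower bound in \eqref{BS}. These results leave open the dimension of $\cW^\theta_\cM(\tau)$, and whether it depends on the shape of $\cM$ inside $\cL$. We answer both questions.

Let $V$ be the space of functions on $\cM$ spanned by $1,y_1,\dots,y_n,\theta$. Fix a Euclidean norm $\nv{\cdot}$ on $V$ with $\nv{1}=1$. For $a=(a_0,\va)\in\R^{n+1}$ define elements of $V$ by
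$$
L_a(\vy):=a_0+\va\cdot\vy,\qquad F_a:=L_a+\theta .
$$
Let $\omega_\theta$ be the supremum of the $w\ge0$ such that $\nv{F_a}<|\va|^{-w}$ for infinitely many $a\in\Z^{n+1}$ with $\va\ne0$, where $\sup\emptyset:=0$. Let $\omega_0$ be this exponent for $\theta\equiv0$. If $\cL$ is written as $\{(\vx,(1,\vx)A)\}$, then $\omega_0$ is the ordinary Diophantine exponent of the matrix $A$. We call $\theta$ \emph{affine} if it is the restriction of an affine function. If $\theta$ is not affine, then $\nv{F_a}$ is bounded away from zero and $\omega_\theta=0$. Clearly
\begin{equation}\label{trivial}
\cW^\theta_\cM(\tau)=\cM\qquad\text{if}\quad\tau<\omega_\theta .
\end{equation}

Give the projective space $\PP(V)$ the metric $d$ defined by the sine of the angle, and set
$$
\Omega_k:=\bigcup_{\substack{a\in\Z^{n+1},\ F_a\ne0\\ 2^{k-1}<|\va|\le2^k}}B\Big([F_a],\frac{\Psi(\va)}{\nv{F_a}}\Big),\qquad
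\sigma:=\inf\Big\{s>0:\sum_{k=1}^\infty\cH^s_\infty(\Omega_k)<\infty\Big\}.
$$
Here $\cH^s_\infty$ is Hausdorff content and $\inf\emptyset:=\infty$. The number $\sigma$ involves only $\Psi$ and the linear relations between $1,y_1,\dots,y_n,\theta$. Our main result is the following.

\begin{theorem}\label{T1}
Let $\Psi$ be a doubling multivariable approximating function. Suppose that for some $\ve_0>0$
\begin{equation}\label{noncrit}
\Psi(\va)\le|\va|^{-\ve_0}\min\{1,\nv{F_a}\}\qquad\text{for all $a\in\Z^{n+1}$ with $|\va|$ large.}
\end{equation}
Then
$$
\dim\cW^\theta_\cM(\Psi)=m-1+\min\{1,\sigma\}.
$$
\end{theorem}

For power functions, \eqref{noncrit} says that $\tau>\omega_\theta$. So Theorem~\ref{T1} and \eqref{trivial} give the dimension for every $\cM$, every $\theta$ and every positive $\tau\ne\omega_\theta$. When $\tau$ also exceeds $\omega_0$, the answer takes the classical form.

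\begin{theorem}\label{T2}
Formula \eqref{BS} holds whenever $\tau\ge n$ and $\tau>\max\{\omega_0,\omega_\theta\}$.
\end{theorem}

The next statement concerns Hausdorff measure. Put $\tau_\psi:=\liminf_{t\to\infty}(-\log\psi(t))/\log t$.

\begin{theorem}\label{T3}
Let $0<s\le1$, let $\psi$ be non-increasing and let $\Sigma:=\sum_{t=1}^\infty t^n(\psi(t)/t)^s$.
\begin{itemize}
\item[\rm(a)] Suppose that $\theta$ is not affine, or that $\tau_\psi>\max\{\omega_0,\omega_\theta\}$. If $\Sigma<\infty$, then $\cH^{m-1+s}(\cW^\theta_\cM(\psi))=0$.
\item[\rm(b)] Suppose that $\omega_0<n$. If $\Sigma=\infty$, then $\cH^{m-1+s}(\cW^\theta_\cM(\psi))=\cH^{m-1+s}(\cM)$.
\end{itemize}
\end{theorem}

Convergence of $\Sigma$ forces $\tau_\psi\ge n$. Theorem~\ref{T3} is therefore a complete zero--full law whenever $\max\{\omega_0,\omega_\theta\}<n$. Our last result shows that the borderline cases behave differently.

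\begin{theorem}\label{T4}
\begin{itemize}
\item[\rm(a)] For every $\tau>2$ there is a line in $\R^2$ with $\omega_0=\tau$, containing open segments $\cM$ and $\cM'$ such that $\cW_\cM(\tau)=\cM$ and $\dim\cW_{\cM'}(\tau)\le3/(\tau+1)$.
\item[\rm(b)] There are a plane $\cL\subset\R^3$ and an arc $\cM$ of a parabola in $\cL$ with the following property. The set $\cW_\cL(\psi)$ is null in $\cL$ for every non-increasing $\psi$ with $\sum t^2\psi(t)<\infty$, yet $\cW_\cM(\psi)=\cM$ for one such $\psi$.
\end{itemize}
\end{theorem}

By part (a), no formula in terms of the affine hull can cover the exponent left out by Theorem~\ref{T1}. Part (b) gives a negative answer to Kleinbock's question.

\subsection{Remarks and corollaries}

The space $V$ is the space of affine functions on the affine hull of the graph of $\theta$ in $\R^{n+1}$. Hence Theorem~\ref{T1} gives an inheritance principle for Hausdorff dimension.

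\begin{corl}\label{C1}
Under the hypotheses of Theorem~\ref{T1}, the number $\dim\cM-\dim\cW^\theta_\cM(\Psi)$ depends only on $\Psi$ and on the affine hull of the graph of $\theta$. In particular, if $\theta$ is constant and $\cL$ is the affine hull of $\cM$, then
$$
\dim\cM-\dim\cW^\theta_\cM(\Psi)=\dim\cL-\dim\cW^\theta_\cL(\Psi).
$$
\end{corl}

In the homogeneous case, Theorem~\ref{T2}, \eqref{trivial} and Dirichlet's theorem combine as follows.

\begin{corl}\label{C2}
Let $\omega:=\max\{n,\omega_0\}$. Then
$$
\dim\cW_\cM(\tau)=\begin{cases}m&\text{if }\tau<\omega,\\[1ex] m-1+\dfrac{n+1}{\tau+1}&\text{if }\tau>\omega.\end{cases}
$$
In particular, the lower bound of \cite{DD} is an equality for every extremal analytic manifold.
\end{corl}

Thus the arithmetic of $\cL$ enters through a single number, and the dimension jumps at $\tau=\omega$ when $n<\omega<\infty$. For non-affine $\theta$ there is no exceptional exponent. Let $D(H,r)$ be the least number of balls of radius $r$ in $V$ that cover $\{L_a:a\in\Z^{n+1},\,|a|\le H\}$.

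\begin{corl}\label{C3}
If $\theta$ is not affine, then for every $\tau>0$
$$
\dim\cW^\theta_\cM(\tau)=m-1+\min\Big\{1,\ \limsup_{H\to\infty}\ \inf_{H^{-\tau}\le r\le1}\frac{\log D(H,r)}{\log(H/r)}\Big\}.
$$
\end{corl}

\noindent\emph{Remark 1.} The weighted functions $\max\{1,|a_1|^{1/v_1},\dots,|a_n|^{1/v_n}\}^{-\tau}$ and the multiplicative functions $\prod_i\max\{1,|a_i|\}^{-\tau}$ are doubling. They fall under Theorem~\ref{T1} whenever \eqref{noncrit} holds.

\smallskip

\noindent\emph{Remark 2.} For non-degenerate $\cM$ we have $\omega_0=\omega_\theta=0$, and Theorems~\ref{T2} and \ref{T3} reduce to the statements predicted by the generalised Baker--Schmidt problem. The proofs include this case, but the contribution of the paper is the theory without non-degeneracy. There \eqref{BS} can fail, as Corollary~\ref{C3} shows when $\cL$ is a proper rational subspace.

\smallskip

\noindent\emph{Remark 3.} With $s=1$, Theorem~\ref{T3} extends the Groshev type theorem of \cite{BGGV} from affine subspaces to their analytic submanifolds, and needs no higher exponents. For non-affine $\theta$, part (a) needs no Diophantine condition at all. The higher exponents were removed from the criterion for extremality by Huang \cite{Hu2}.

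\smallskip

\noindent\emph{Remark 4.} The proofs use neither quantitative non-divergence nor transference. At a fixed point, the values of the functions $L_a$ with $a$ in a convex body occupy a bounded number of ranges of scales. In the gaps between these ranges, all nearby approximable points lie close to a single hypersurface. This yields a covering estimate (Proposition~\ref{cover}) that does not refer to heights, and so is insensitive to degeneracy. It gives all the upper bounds. It also implies an analogue of Kaufman's projection theorem \cite{Ka} (Proposition~\ref{proj}), which takes the place of ubiquity in the lower bound of Theorem~\ref{T1}.

\subsection{Possible developments}

\noindent\emph{Measure at the critical dimension.} When $\omega_0\ge n$ we prove no divergence statement for Hausdorff measure. It is natural to ask whether Theorem~\ref{T3}(b) holds as soon as $\tau_\psi>\omega_0$.

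\medskip

\noindent\emph{Other settings.} The number theory in \S\ref{prog} is limited to counting lattice points in convex sets. One may therefore hope for complex and $p$-adic versions. Non-monotonic approximating functions are not treated here.

\subsection{Global assumptions and conventions}

We cover $\cM$ by countably many patches $\vf(U)$, where $U=[0,1)^m$ and $\vf=(f_1,\dots,f_n)$ is analytic and bi-Lipschitz on a neighbourhood of $[-1,2]^m$. After relabelling the coordinates we may assume that $f_1$ is a non-constant affine function of $x_1$. Sections~\ref{prog} and \ref{dimth} use only that $\vf$ and $\theta$ are analytic and that $f_1$ is non-constant.

By analytic continuation, the map $F\mapsto F\circ\vf$ is injective on $V$. We identify $F$ with $F\circ\vf$ and work with
$$
\cA:=\big\{\vx\in U:\ |F_a(\vx)|<\Psi(\va)\text{ for infinitely many }a\in\Z^{n+1}\big\}.
$$
Let $|\nabla^kF|$ be the largest modulus of a partial derivative of order $k$. No non-zero $F\in V$ vanishes to infinite order at a point. By compactness there is an $l\ge2$ such that
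\begin{equation}\label{ftype}
\max_{0\le k\le l}|\nabla^kF(\vx)|\asymp\nv F\quad\text{and}\quad|\nabla^{l+1}F(\vx)|\ll\nv F\qquad(F\in V,\ \vx\in[-1,2]^m).
\end{equation}

\noindent\emph{Notation.} The constants implied by $\ll$, $\asymp$ and $O(\cdot)$ may depend on $\vf$, $\theta$, $\Psi$ and fixed exponents. They never depend on heights, scales or convex sets. A \emph{dyadic number} is an integer power of $2$. Dyadic cubes are half-open, $|\cdot|_m$ is Lebesgue measure, and $\cN(E,r)$ is the number of dyadic cubes of side $r$ that meet $E$. For $s\le1$ let
$$
\cC^s(E):=\inf\sum_i r_i^{m-1+s},
$$
where the infimum is over countable covers of $E$ by dyadic cubes with sides $r_i$. We call the sum the \emph{cost} of the cover. If $\sum_k\cC^s(E_k)<\infty$, then $\cH^{m-1+s}(\limsup E_k)=0$.

\section{Small values of progressions of functions}\label{prog}

The aim of this section is to prove Propositions~\ref{cover} and \ref{proj}.

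\subsection{Preliminaries}

A \emph{body} is a compact convex subset of $\R^{n+1}$ that is symmetric about the origin. Its interior may be empty. For $X\subset\R^{n+1}$ we write $\#X$ for the number of integer points in $X$.

\begin{lemma}\label{doub}
If $K$ is a body and $\lambda\ge1$, then every translate of $\lambda K$ contains at most $(4\lambda+1)^{n+1}\#K$ integer points.
\end{lemma}

\begin{proof}
Take a maximal subset of $\lambda K$ whose non-zero differences lie outside $\frac12K$. Comparing volumes in the span of $K$ shows that it has at most $(4\lambda+1)^{n+1}$ elements. The corresponding translates of $\frac12K$ cover $\lambda K$. Any translate of $\frac12K$ contains at most $\#K$ integer points, since their differences lie in $K$.
\end{proof}

\begin{lemma}\label{gaps}
Let $K$ be a body, $\ell$ a linear form and $\delta>0$. The values $|\ell(a)|\ge\delta$ with $a\in K\cap\Z^{n+1}$ lie in at most $n+2$ intervals $[u_i,v_i]\subset[\delta,\infty)$ such that
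$$
\prod_i\frac{v_i}{u_i}\ \ll\ \frac{\#K}{\#\{a\in K:|\ell(a)|\le\delta\}} .
$$
The implied constant depends only on $n$.
\end{lemma}

\begin{proof}
Let $P(t):=\{a\in K\cap\Z^{n+1}:|\ell(a)|\le t\}$. Put $u_0:=\delta$, let $u_1<\dots<u_p$ be the values $t>\delta$ at which the span of $P(t)$ grows, and put $u_{p+1}:=\infty$. Let $v_i$ be the largest among $u_i$ and the values $|\ell(a)|<u_{i+1}$ with $a\in K\cap\Z^{n+1}$. Since $P(v_i)\subset P(u_{i+1})$, it suffices to prove that
\begin{equation}\label{onegap}
(v/u)\,\#P(u)\ll\#P(v)\qquad\text{for }u=u_i,\ v=v_i .
\end{equation}

Assume that $v>u$ and take $b\in P(v)$ with $\ell(b)=v$. Then $b$ lies in the span of $P(u)$. Choose a basis of this span inside $P(u)$. For $0\le\lambda\le1$, rounding the coordinates of $\lambda b$ in this basis gives an integer point $b_\lambda\in(n+2)K$ with $|\ell(b_\lambda)-\lambda v|\le(n+1)u$. Let $\lambda$ run through the multiples of $(2n+5)u/v$. The sets $b_\lambda+P(u)$ are then disjoint, because $\ell$ separates them. They lie in $(n+3)\{a\in K:|\ell(a)|\le v\}$. Now \eqref{onegap} follows from Lemma~\ref{doub}.
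\end{proof}

We also need a sublevel set estimate of a standard kind, in covering form.

\begin{lemma}\label{sub}
Given $j\ge1$ and $A\ge1$ there is $c>0$ with the following property. Let $g$ be a $C^{j+1}$ function on $[-1,1]^m$ with $|\nabla^{j+1}g|\le A$ and $A^{-1}\le|\nabla^jg(0)|\le A$. Then for $0<\ve\le1$ the set
$$
Y:=\{\vz:\ |\vz|\le c,\ |g(\vz)|\le A\ve^j\}
$$
is covered by $O(\ve^{1-m})$ cubes of side $\ve$. The constants depend only on $m$, $j$ and $A$.
\end{lemma}

\begin{proof}
The form $v\mapsto\partial_v^jg(0)$ has modulus $\gg1$ on a cube of side $\asymp1$ inside $[-1,1]^m$. Let $\Gamma$ be an equally spaced grid of $(j+1)^m$ points in that cube. By Lagrange interpolation, $|\nabla^kg(\vz)|\ll\max_{v\in\Gamma}|\partial^k_vg(\vz)|$ for all $\vz$ and all $k\le j$. Choose $c$ so small that $|\partial_v^jg|\asymp1$ on $\{|\vz|\le2c\}$ for each $v\in\Gamma$. We may assume that $\ve\le c$.

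If $\vz$ is within $\ve$ of $Y$, then Taylor's formula at $\vz$ gives
\begin{equation}\label{near}
|g(\vz)|\ll\max_{1\le k\le j}|\partial_v^kg(\vz)|\,\ve^k
\end{equation}
for some $v\in\Gamma$. It is enough to show that, for each $v$, the points $|\vz|\le2c$ satisfying \eqref{near} have measure $O(\ve)$.

Restrict $g$ to a chord of $\{|\vz|\le2c\}$ in the direction $v$ and call the restriction $h$. By Rolle's theorem, $h,h',\dots,h^{(j-1)}$ have $O(1)$ zeros. Let $t$ be at distance $\rho>0$ from the set formed by these zeros and the ends of the chord. Suppose that $|h^{(k)}|\asymp\mu$ on an open interval $J$ centred at $t$, of length $\asymp\rho$ and at most $2\rho$. Then $h^{(k-1)}$ is monotonic and has no zero on $J$, so $|h^{(k-1)}|\gg\rho\mu$ on $\frac12J$. Its oscillation is $O(\rho\mu)$, so $|h^{(k-1)}|$ is comparable to a constant on $\frac12J$.

Descending from $k=j$, we obtain $|h(t)|\gg\rho^k|h^{(k)}(t)|$ for $1\le k\le j$. Hence \eqref{near} forces $\rho\ll\ve$, and Fubini's theorem completes the proof.
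\end{proof}

\subsection{The covering estimate}

Say that a body $K$ \emph{controls} a set $\cG\subset V$ if every difference of two members of $\cG$ equals $L_a$ for some $a\in K\cap\Z^{n+1}$. Put
$$
\mu_K(\vx,\delta):=\frac{\#K}{\#\{a\in K:|L_a(\vx)|\le\delta\}} .
$$
Up to a constant, this counts the values $L_a(\vx)$ at resolution $\delta$. It is at most $\#K$.

Suppose that $\eta\le\nv F\le2\eta$ and $|F(\vx)|\le\delta\le\eta$. Then there are dyadic numbers $r_1\le\dots\le r_l\le1$ such that
\begin{equation}\label{type}
\max\Big\{\delta,\ \max_{1\le k\le l}|\nabla^kF(\vx)|\,r^k\Big\}\ \asymp\ \phi(r):=\eta\prod_{i=1}^l\max\{r,r_i\}\qquad(0\le r\le1).
\end{equation}
Indeed, the logarithm of the left side is a convex piecewise linear function of $\log r$ with slopes in $\{0,\dots,l\}$. By \eqref{ftype}, the left side is $\asymp\eta$ at $r=1$. Take for $r_i$ a dyadic number nearest to the point from which the slope is at least $i$, or $r_i=1$ if there is no such point in $(0,1)$.

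We call $\vr=(r_1,\dots,r_l)$ the \emph{type} of $F$ at $\vx$. It plays the role of the distances to the roots in Sprind\v zuk's classification of polynomials \cite{Sp}. Putting $r=0$ in \eqref{type} gives
\begin{equation}\label{prod}
r_1\cdots r_l\asymp\delta/\eta .
\end{equation}
In particular there are $O(\log^l(2\eta/\delta))$ types.

\begin{prop}\label{cover}
Let $0<\delta\le\eta$ and $M>0$. Let the body $K$ control $\cG$, and suppose that $\eta\le\nv F\le2\eta$ for all $F\in\cG$. Fix a type $\vr$ and a dyadic cube $Q\subset U$ of side $R$. Let $E$ be the set of $\vx\in Q$ such that $\mu_K(\vx,\delta)\le M$ and some $G_\vx\in\cG$ satisfies $|G_\vx(\vx)|\le\delta$ and has type $\vr$ at $\vx$. Then $E$ is a union of $O(\log^{2n+4}(2\eta/\delta))$ sets $E'$, each of which satisfies
\begin{equation}\label{prodineq}
\prod_{i:\ r_i\le R}\Big(\cN(E',r_i)\,(r_i/R)^{m-1}\Big)\ \ll\ M .
\end{equation}
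\end{prop}

\begin{proof}
By Taylor's formula, \eqref{ftype} and \eqref{type}, there is a constant $C$ such that $C\phi\ge\delta$ and
\begin{equation}\label{diff}
|G_\vy(\vx)-G_\vx(\vx)|\le C\phi(r)\qquad(\vx,\vy\in E,\ |\vx-\vy|\le r\le1).
\end{equation}

For $\vx\in E$ apply Lemma~\ref{gaps} to the form $a\mapsto L_a(\vx)$. Let $S(\vx)$ be the set of dyadic $t\in(r_1,R]$ for which $[C\phi(t/2),C\phi(t)]$ meets one of the resulting intervals. Each interval $[u,v]$ contributes a block of consecutive dyadic numbers. The product of $\phi(t)/\phi(t/2)$ over this block is at most $4^lv/u$. Partition $E$ according to the value of $S(\vx)$. This gives the required number of sets $E'$.

Fix one of them, with $S(\vx)=S$. Let $S_i$ be the number of $t\in S$ with $t>r_i$. The ratio $\phi(t)/\phi(t/2)$ equals $2^j$, where $j$ is the number of indices $i$ with $r_i<t$. Therefore
$$
\prod_{i=1}^l2^{S_i}=\prod_{t\in S}\frac{\phi(t)}{\phi(t/2)}\ll M .
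$$
It remains to show that
\begin{equation}\label{each}
\cN(E',r_i)\ll2^{S_i}(R/r_i)^{m-1}\qquad\text{if }r_i\le R.
\end{equation}

Split $[r_i,R]$ into $O(1)$ intervals $[r',r]$ with dyadic ends, in such a way that $(r',r)$ contains none of $r_1,\dots,r_l$, and either all or none of the dyadic $t\in(r',r]$ belong to $S$. In the first case we simply note that a cube of side $r$ has $(r/r')^m$ subcubes of side $r'$. In the second case we claim that at most $O((r/r')^{m-1})$ of these subcubes meet $E'$. Multiplying these bounds gives \eqref{each}.

To prove the claim put $\ve:=r'/r$. We may assume that $\ve$ is small. Let $\vx,\vy\in E'$ with $|\vx-\vy|\le r$. The left side of \eqref{diff} equals $|L_a(\vx)|$ for an integer point $a\in K$. By the definition of $S(\vx)$, it cannot lie in $[C\phi(r'),C\phi(r)]$. So it is less than $C\phi(r')$, and
\begin{equation}\label{pinned}
|G_\vy(\vx)|\le2C\phi(r').
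\end{equation}

Let $j\ge1$ be the number of entries of $\vr$ that do not exceed $r'$. Then $\phi(tr)=t^j\phi(r)$ for $\ve\le t\le1$. Put $g(\vz):=G_\vy(\vy+r\vz)/\phi(r)$. By \eqref{ftype} and \eqref{type}, the derivatives of $g$ of order at most $l+1$ are $O(1)$ on $[-1,1]^m$. Moreover
\begin{equation}\label{gtype}
\max\Big\{\delta/\phi(r),\ \max_{1\le k\le l}|\nabla^kg(0)|\,t^k\Big\}\asymp t^j\qquad(\ve\le t\le1).
\end{equation}
Taking $t=\ve$ gives $\delta/\phi(r)\ll\ve^j$ and $|\nabla^kg(0)|\ll\ve^{j-k}$ for $1\le k<j$. So at $t=\sqrt\ve$ every term of \eqref{gtype} other than the one with $k=j$ is $O(t^{j+1})$. It follows that $|\nabla^jg(0)|\asymp1$.

Thus Lemma~\ref{sub} applies to $g$. By \eqref{pinned}, the part of $E'$ within $cr$ of $\vy$ is covered by $O(\ve^{1-m})$ cubes of side $r'$. The part of $E'$ in a cube of side $r$ is covered by $O(1)$ such neighbourhoods. This proves the claim.
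\end{proof}

\begin{corl}\label{content}
Let $K$, $\cG$, $\delta$, $\eta$, $M$ be as in Proposition~\ref{cover} and let $0<s\le1$. Let $E$ be the set of $\vx\in U$ such that $\mu_K(\vx,\delta)\le M$ and $|F(\vx)|\le\delta$ for some $F\in\cG$. Then
$$
\cC^s(E)\ \ll\ \big(M(\delta/\eta)^s\big)^{1/l}\log^{O(1)}(2\eta/\delta).
$$
\end{corl}

\begin{proof}
Apply Proposition~\ref{cover} with $Q=U$ to each type. By \eqref{prodineq} and \eqref{prod},
$$
\cC^s(E')^l\le\prod_{i=1}^l\cN(E',r_i)\,r_i^{m-1+s}\ll M(\delta/\eta)^s .
$$
Now sum over the sets $E'$ and the types.
\end{proof}

\subsection{The projection estimate}

The next statement says that if the functions $L_a$ are not concentrated in $V$, then for most $\vx$ their values at $\vx$ are not concentrated either.

\begin{prop}\label{proj}
Let $0<s\le1$, let $A\ge1$ and let $\delta\le\rho$ be dyadic. Let $K$ be a body on which $\nv{L_a}\le\rho$, and suppose that
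$$
\#\{a\in K:\nv{L_a}\le r\}\le(r/\rho)^s\,\#K\qquad\text{for all dyadic }r\in[\delta,\rho].
$$
Then there is a set $Z$ with $\cC^s(Z)\ll A^{-1/l}\log^{O(1)}(2\rho/\delta)$ such that for $\vx\in U\setminus Z$
$$
\#\{a\in K:|L_a(\vx)|\le r\}\le2A\,(r/\rho)^s\,\#K\qquad\text{for all dyadic }r\in[\delta,\rho].
$$
\end{prop}

\begin{proof}
For dyadic $r,\eta$ with $\delta\le r\le\eta<\rho$, put $K_\eta:=\{a\in K:\nv{L_a}\le2\eta\}$. Let $\cG_\eta$ consist of the $L_a$ with $a\in K_\eta\cap\Z^{n+1}$ and $\nv{L_a}>\eta$. Let $Z(r,\eta)$ be the set of $\vx\in U$ such that
$$
\mu_{K_\eta}(\vx,r)\le A^{-1}(\eta/r)^s\qquad\text{and}\qquad|F(\vx)|\le r\ \text{ for some }F\in\cG_\eta .
$$
The body $2K_\eta$ controls $\cG_\eta$, and $\mu_{2K_\eta}\ll\mu_{K_\eta}$ by Lemma~\ref{doub}. So Corollary~\ref{content} gives the required bound for the union $Z$ of the sets $Z(r,\eta)$.

Let $\vx\notin Z$, fix $r$, and let $P$ be the set of integer points $a\in K$ with $|L_a(\vx)|\le r$. If $\nv{L_a}\le r$ on $P$, the hypothesis gives the result. Otherwise choose a dyadic $\eta$ with $\eta<\max_{a\in P}\nv{L_a}\le2\eta$. Then $r\le\eta<\rho$ and $P\subset K_\eta$. Since $\vx\notin Z(r,\eta)$,
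$$
\#P=\frac{\#K_\eta}{\mu_{K_\eta}(\vx,r)}\le A(r/\eta)^s(2\eta/\rho)^s\,\#K\le2A(r/\rho)^s\,\#K ,
$$
as required.
\end{proof}

\section{The dimension theory}\label{dimth}

Here we prove Theorems~\ref{T1} and \ref{T2} and Corollary~\ref{C3}. In this section $\Psi$ is doubling and satisfies \eqref{noncrit}. Fix $\kappa_0\ge1$ such that
\begin{equation}\label{kappa}
\Psi(\lambda\va)\gg\lambda^{-\kappa_0}\Psi(\va)\quad(\lambda\ge1),\qquad\text{and hence}\qquad\Psi(\va)\gg|\va|^{-\kappa_0}\quad(|\va|\ge1).
\end{equation}

\subsection{Admissible exponents}

Let $T$ be a non-zero vector in $\{0,1,2,4,8,\dots\}^n$ and write $H:=|T|$. Define
\begin{align*}
K(T,r)&:=\{a\in\R^{n+1}:\ |a_i|\le T_i\ (1\le i\le n),\ \nv{L_a}\le r\},\qquad N_T(r):=\#K(T,r),\\
\cF(T,\eta)&:=\{F_a:\ a\in\Z^{n+1},\ |a_i|\le T_i\ (1\le i\le n),\ \eta\le\nv{F_a}\le2\eta\}.
\end{align*}
The body $4K(T,\eta)$ controls $\cF(T,\eta)$. When $T=(H,\dots,H)$ we write $H$ in place of $T$, and then allow any real $H\ge1$. As $1$ and $f_1$ are linearly independent,
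\begin{equation}\label{easy}
N_H(r)\ll\max\{1,r\}^2H^{n-1},\qquad\text{and}\qquad N_H(r)\asymp H^{n+1}\ \text{ if }r\asymp H.
\end{equation}

\begin{lemma}\label{covnum}
Fix $\lambda>0$ and let $0<r\le\eta$. The least number of balls of radius $r$ in $V$ that cover $\{L_a:a\in\lambda K(T,\eta)\cap\Z^{n+1}\}$ is $\asymp N_T(\eta)/N_T(r)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{doub} there are $\asymp N_T(\eta)$ points $a$, and each ball accounts for $O(N_T(r))$ of them. Conversely, take points $a$ for which the $L_a$ are $3r$-separated. The sets $a+K(T,r)$ are disjoint and lie in $(\lambda+1)K(T,\eta)$. So there are $O(N_T(\eta)/N_T(r))$ of them.
\end{proof}

\begin{lemma}\label{sep}
There is $\ve_1>0$ such that $\eta\ge H^{\ve_1}\Psi(T)$ whenever $H$ is large and $\cF(T,\eta)\ne\emptyset$.
\end{lemma}

\begin{proof}
Let $F_a\in\cF(T,\eta)$ and put $\kappa:=\ve_0/(2\kappa_0)$. If $|\va|\ge H^\kappa$, then \eqref{noncrit} and monotonicity give $\nv{F_a}\ge H^{\kappa\ve_0}\Psi(T)$. Otherwise \eqref{noncrit} and \eqref{kappa} give $\nv{F_a}\gg H^{-\ve_0/2}\ge H^{\ve_0/2}\Psi(T)$. For bounded $\va$ we use here that the non-zero values of $\nv{F_a}$ are bounded below.
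\end{proof}

\begin{definition}
A number $s\in(0,1]$ is \emph{admissible} if for every $\ve>0$ there are pairs $(T,\eta)$, with $\eta$ dyadic and $H$ arbitrarily large, such that
\begin{itemize}
\item[(i)] $\cF(T,\eta)$ contains $F$ and $G$ with $d([F],[G])\ge H^{-\ve}$, and
\item[(ii)] $N_T(r)\le H^\ve(r/\eta)^sN_T(\eta)$ for all $r$ with $\Psi(T)\le r\le\eta$.
\end{itemize}
Let $s^*$ be the supremum of the admissible numbers.
\end{definition}

Every $F\in\cF(T,\eta)$ satisfies $d([F],[1])\ll H/\eta$. So (i) implies that $\eta\ll H^{1+\ve}$.

Call a pair \emph{standard} if $T=(H,\dots,H)$ and $\eta$ is a fixed small dyadic multiple of $H$. Standard pairs satisfy (i), as the functions $a_0+\theta$ and $a_1f_1+\theta$ show. By \eqref{kappa} and \eqref{easy} they satisfy (ii) with $s=2/(\kappa_0+1)$. Hence $s^*>0$. The next two subsections prove that
\begin{equation}\label{dimA}
\dim\cA=m-1+s^* .
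\end{equation}

\subsection{Establishing the upper bound}

\begin{prop}\label{upper}
If $s\in(0,1]$ is not admissible, then $\cH^{m-1+s}(\cA)=0$ and $\sum_k\cH^s_\infty(\Omega_k)<\infty$.
\end{prop}

\begin{proof}
There is $\ve\in(0,\ve_1)$ such that (i) or (ii) fails for every pair with $H$ large. Attach to $\va\ne0$ the least $T$ with $|a_i|\le T_i$ for all $i$. Then $\Psi(\va)\ll\Psi(T)$ by doubling.

Functions with $\nv{F_a}>H^2$ give no solutions in $U$ when $H$ is large. Their contribution to $\Omega_k$, where $H=2^k$, lies within $O(1/H)$ of $[1]$. By Lemma~\ref{sep} and \eqref{kappa}, the remaining functions fall into $O(k^{n+1})$ families $\cF(T,\eta)$. For such a family let $E$ be the set of solutions $\vx\in U$, and let $\Omega$ be its contribution to $\Omega_k$. It suffices to bound $\cC^s(E)$ and $\cH^s_\infty(\Omega)$ by a fixed negative power of $H$.

Suppose that (i) fails and fix $F\in\cF(T,\eta)$. By Lemma~\ref{sep}, $\Omega$ lies within $O(H^{-\ve})$ of $[F]$, and $|F|\ll H^{-\ve}\eta$ on $E$. Apply Corollary~\ref{content} with $\cG=\{F\}$, $K=\{0\}$ and $M=1$.

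Suppose that (ii) fails at $r$. Then $N_T(\eta)/N_T(r)<H^{-\ve}(\eta/r)^s$, and in particular $r<H^{-\ve}\eta$. Lemma~\ref{covnum} gives $\cH^s_\infty(\Omega)\ll H^{-\ve}$. Let $K:=4K(T,\eta)$ and let $\delta$ be a large constant multiple of $r$. Then $|L_a(\vx)|\le\delta$ on $K(T,r)$, so $\mu_K(\vx,\delta)\ll N_T(\eta)/N_T(r)$ for all $\vx\in U$. Corollary~\ref{content} gives $\cC^s(E)\ll H^{-\ve/l}\log^{O(1)}H$.
\end{proof}

\subsection{Establishing the lower bound}

We use the following result of Falconer \cite{Fa}. \emph{Let $0<t_0\le m$ and let $O_1,O_2,\dots$ be open subsets of $\R^m$. Suppose that for all $j$, all $0<t<t_0$ and all dyadic cubes $Q$, the sets $O_j\cap Q$ and $Q$ have the same $t$-dimensional dyadic content. Then $\dim\bigcap_jO_j\ge t_0$.} It has the following consequence, a version of which is due to He \cite{He}.

\begin{lemma}\label{limsup}
Let $0<s\le1$ and $c>0$. Let $O_k$ be open sets contained in a dyadic cube $Q_0\subset U$. Suppose that $\liminf_k\cC^s(O_k\cap Q)\ge c|Q|_m$ for every dyadic cube $Q\subset Q_0$. Then $\dim\limsup O_k\ge m-1+s$.
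\end{lemma}

\begin{proof}
Let $O:=\bigcup_{k\ge j}O_k$, let $1-m<s'<s$, and let $Q\subset Q_0$ have side $r$. Choose a dyadic $\rho\le r$ with $c\rho^{s'-s}\ge r^{s'-1}$. Consider a cover of $O\cap Q$ by disjoint dyadic subcubes of $Q$, with cost measured by $\cC^{s'}$. A cube of side at least $\rho$ costs at least $r^{s'-1}$ times its volume. In each cube of side $\rho$ not contained in one of these, the cover costs at least $\rho^{s'-s}c\rho^m\ge r^{s'-1}\rho^m$. Hence $\cC^{s'}(O\cap Q)=r^{m-1+s'}=\cC^{s'}(Q)$.

Extend $O$ periodically from $Q_0$ to $\R^m$. The equality then holds for all dyadic cubes, by the same comparison with volume. Now apply Falconer's theorem.
\end{proof}

\begin{prop}\label{lower}
If $s$ is admissible, then $\dim\cA\ge m-1+s$.
\end{prop}

\begin{proof}
Fix $0<s_2<s_1<s$. Take a sequence of pairs $(T,\eta)$ with $H\to\infty$ that satisfy (i) and (ii) with $\ve=o(1)$. Put $\kappa:=\ve_1(s-s_1)$ and let $\delta$ be the dyadic number with $1\le\delta H^\kappa/\Psi(T)<2$. By Lemma~\ref{sep} we have $(\Psi(T)/\eta)^s\le(\delta/\eta)^{s_1}$. Since $N_T$ is non-decreasing, (ii) extends to
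\begin{equation}\label{ext}
N_T(r)\le H^{o(1)}(r/\eta)^{s_1}N_T(\eta)\qquad(\delta\le r\le\eta).
\end{equation}
Fix $c>0$ so small that $c':=(n+2)c/(s_1-s_2)$ satisfies $c'<\ve_1$ and $\kappa_0c'<\kappa$.

\medskip

\noindent\textbf{Choosing a scale.} Let $\rho$ maximise $N_T(\rho)\rho^{-s_2}$ among the dyadic numbers in $[\delta,H^{-c}\eta]$. Comparing with the largest of these numbers and using Lemma~\ref{doub}, we get
$$
N_T(\rho)\rho^{-s_2}\gg H^{-(n+1)c}N_T(\eta)\eta^{-s_2}.
$$
Together with \eqref{ext} this gives $\rho\ge H^{-c'}\eta\ge2\delta$ for large $H$.

By maximality, $K:=K(T,\rho)$ satisfies the hypothesis of Proposition~\ref{proj} with exponent $s_2$. Let $Z$ be the exceptional set for $A:=H^{c(1-s_2)/2}$. As $\log(2\rho/\delta)\ll\log H$, we have $\cC^{s_2}(Z)\to0$. Maximality also gives $N_T(\rho/2)<N_T(\rho)$. So there is an integer point $b\in K$ with $\rho/2<\nv{L_b}\le\rho$.

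\medskip

\noindent\textbf{Constructing the approximations.} By (i), some $F_a\in\cF(T,\eta)$ lies at distance $\eta^*\ge H^{-o(1)}\eta$ from the line $\R L_b$. Write $F_a=\eta^*g_0+\lambda L_b$, where $g_0$ and $g_1:=L_b/\nv{L_b}$ are orthonormal. Put
$$
\gamma:=\nv{L_b}/\eta^*,\qquad\delta^*:=\delta/\eta^* .
$$
Then $\delta^*\le\gamma\le H^{-c+o(1)}$, and both $|\lambda|$ and $1/\gamma$ are $O(H^{c'})$.

Passing to a subsequence, we may assume that $(g_0,g_1)$ tends to an orthonormal pair $(h_0,h_1)$. The function $u:=-h_0/h_1$ is not constant. So there is a point inside $U$ at which $h_1\ne0$ and $\partial_iu\ne0$ for some $i$. Near this point we can find a dyadic cube $Q_0\subset U$ and a bounded open interval $I\supset u(\overline{Q_0})$ such that
\begin{equation}\label{trans}
|h_1|\gg1\quad\text{and}\quad|\partial_i(h_0+th_1)|\gg1\qquad\text{on $Q_0$, for all }t\in I.
\end{equation}
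From now on the constants may depend on these choices.

Choose an integer $k$ uniformly among the $\asymp1/\gamma$ integers for which $t:=(\lambda+k)\gamma$ lies in $I$. Independently, choose $e$ uniformly in $K\cap\Z^{n+1}$. Put $a':=a+kb+e$ and
$$
G:=F_{a'}/\eta^*=g_0+tg_1+L_e/\eta^* .
$$
The last term has norm at most $2\gamma$. So $G=h_0+th_1+o(1)$ in $V$, uniformly in $k$ and $e$. In particular $|\partial_iG|\gg1$ and $|\nabla G|\ll1$ on $Q_0$.

Let $O_H$ be the set of interior points $\vx$ of $Q_0$ such that $|G(\vx)|<\delta^*$ for some choice of $k$ and $e$. We have $|a'_j|\ll H^{c'}T_j$ for $1\le j\le n$, so $\Psi(\va')\gg H^{-\kappa_0c'}\Psi(T)$. For large $H$, each $\vx\in O_H$ therefore satisfies $|F_{a'}(\vx)|<\delta<\Psi(\va')$ for some $a'$. As $\delta\to0$, a point of $\limsup O_H$ lies in $\cA$ or on one of countably many smooth hypersurfaces $\{F_{a'}=0\}\cap Q_0$.

It now suffices to verify the hypothesis of Lemma~\ref{limsup} for the sets $O_H$ with exponent $s_2$, since $s_2<s$ is arbitrary. We use the measure
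$$
\nu(X):=\frac1{\delta^*}\,\mathbb E\,\big|\{\vx\in X\cap Q_0:|G(\vx)|<\delta^*\}\big|_m ,
$$
which is carried by $O_H$.

\medskip

\noindent\textbf{The lower estimate for $\nu$.} Fix a dyadic cube $Q\subset Q_0$ with side $r$ and centre $\vx_Q$, and let $c_1$ be a small constant. For large $H$, the event $|t-u(\vx_Q)|\le c_1r$ has probability $\gg r$. On this event $|G(\vx_Q)|\ll c_1r$. Then every line in the $i$-th coordinate direction that passes within $c_1r$ of $\vx_Q$ contains a zero of $G$ in $\frac12Q$. Around that zero, $|G|<\delta^*$ on a segment of length $\gg\delta^*$. Thus
\begin{equation}\label{nulow}
\nu(Q)\gg r^m\qquad\text{for }H\ge H_0(Q),
\end{equation}
with a constant independent of $Q$.

\medskip

\noindent\textbf{The upper estimate for $\nu$.} We claim that for any fixed $C$
\begin{equation}\label{anti}
\operatorname{Prob}\big(|G(\vx)|\le Cr\big)\ll r^{s_2}\qquad(\vx\in Q_0\setminus Z,\ \ \delta^*\le r\le1).
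\end{equation}
If $r\ge\gamma$, then by \eqref{trans} each $e$ admits $O(r/\gamma)$ values of $k$. So the probability is $O(r)$.

If $r<\gamma$, the event forces $|g_0(\vx)+tg_1(\vx)|\ll\gamma$, which leaves $O(1)$ values of $k$. For each of them, $L_e(\vx)$ must lie in a given interval of length $2Cr\eta^*$. The differences of such points $e$ lie in a bounded dilate of the body $\{e'\in K:|L_{e'}(\vx)|\le r\eta^*\}$. Also $\delta\le r\eta^*\le\rho\asymp\gamma\eta^*$. By Lemma~\ref{doub} and Proposition~\ref{proj}, the probability is $\ll\gamma A(r/\gamma)^{s_2}\le r^{s_2}$. This proves \eqref{anti}.

Now let $Q'\subset Q_0$ be a dyadic cube of side $r$ that contains a point $\vx\notin Z$. If $|G|<\delta^*$ somewhere in $Q'$, then $|G(\vx)|\ll\max\{r,\delta^*\}$. The part of $Q'$ where $|G|<\delta^*$ always has measure $O(r^{m-1}\min\{r,\delta^*\})$. So \eqref{anti} gives
\begin{equation}\label{nuup}
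\nu(Q')\ll r^{m-1+s_2}.
\end{equation}

\medskip

\noindent\textbf{Conclusion.} Fix a dyadic cube $Q\subset Q_0$ and cover $(O_H\cup Z)\cap Q$ by dyadic subcubes of $Q$. Replace these by the maximal dyadic subcubes of $Q$ contained in their union. Since $m-1+s_2\le m$, this does not increase the cost.

If the new cover is $\{Q\}$, its cost is at least $|Q|_m$. Otherwise the parent of each of its cubes lies in $Q$ and contains a point outside $Z$. By \eqref{nuup} and \eqref{nulow}, the cost is then $\gg\nu(Q)\gg|Q|_m$. Hence
$$
\cC^{s_2}(O_H\cap Q)+\cC^{s_2}(Z)\gg|Q|_m\qquad\text{for }H\ge H_0(Q).
$$
Since $\cC^{s_2}(Z)\to0$, the hypothesis of Lemma~\ref{limsup} holds.
\end{proof}

\subsection{Proof of Theorem~\ref{T1}}

Propositions~\ref{upper} and \ref{lower} give \eqref{dimA} and the inequality $\min\{1,\sigma\}\le s^*$. It remains to show that $s^*\le s$ whenever $s\le1$ and $\sum_k\cH^s_\infty(\Omega_k)<\infty$.

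Choose a basis $1,h_1,\dots,h_p$ of $V$ and replace each $h_i$ by the coordinate $x_i$ on $\R^p$, keeping the norm. This changes neither $s^*$ nor $\Omega_k$, and $f_1$ stays non-constant. So \eqref{dimA} remains valid, and we may assume that $m=p$ and that $V$ consists of affine functions.

Suppose that $|F_a(\vx)|<\Psi(\va)$, where $2^{k-1}<|\va|\le2^k$ and $k$ is large. Then $F_a-F_a(\vx)$ is non-zero by \eqref{noncrit}, vanishes at $\vx$, and represents a point of $\Omega_k$. Given a subset of $\PP(V)$ of diameter $r$, the zeros in $U$ of its members lie in a slab of width $O(r)$. The $\cC^s$-content of this part of $U$ is $O(r^s)$. So the set of such $\vx$ has content $O(\cH^s_\infty(\Omega_k))$. Therefore $\dim\cA\le m-1+s$, and \eqref{dimA} gives $s^*\le s$. \qed

\subsection{Proof of Theorem~\ref{T2} and Corollary~\ref{C3}}

\begin{lemma}\label{count}
If $w>\omega_0$, then $N_H(r)\ll\max\{1,rH^w\}^{(n+1)/(w+1)}$ for $0<r\le H$.
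\end{lemma}

\begin{proof}
Since $\omega_0$ is finite, $L_a\ne0$ for all non-zero $a\in\Z^{n+1}$. Hence $\nv{L_a}\gg|\va|^{-w}$ when $\va\ne0$. Let $\lambda:=c\max\{1,rH^w\}^{-1/(w+1)}$ with $c$ small. Then $\lambda r\le c$ and $\lambda r(\lambda H)^w\le c$. So the only integer point of $\lambda K(H,r)$ is the origin. Now apply Lemma~\ref{doub}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Put $s_0:=(n+1)/(\tau+1)$. Lemma~\ref{count} with $w=\tau$ gives
$$
N_H(r)\ll(rH^\tau)^{s_0}=H^{n+1}(r/H)^{s_0}\qquad(H^{-\tau}\le r\le H).
$$
So the standard pairs show that $s_0$ is admissible. Conversely, let $s>s_0$. If (i) and (ii) hold, then $\eta\ll H^{1+\ve}$. Using (ii) at $r=H^{-\tau}$ and Lemmas~\ref{doub} and \ref{sep}, we get
$$
1\le H^\ve(\eta H^\tau)^{-s}N_H(\eta)\ll H^{(n+2)\ve}(\eta H^\tau)^{s_0-s}\le H^{(n+2)\ve-\ve_1(s-s_0)} .
$$
This is impossible for small $\ve$ and large $H$. Thus $s^*=s_0$.
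\end{proof}

\begin{proof}[Proof of Corollary~\ref{C3}]
Let $s_0$ be the upper limit in the statement. By Lemma~\ref{covnum}, $D(H,r)\asymp H^{n+1}/N_H(r)$ for $r\le1$. If $s<s_0$ and $s\le1$, then infinitely many standard pairs satisfy (ii). For $r\le1$ this follows from the definition of $s_0$, and for $r\ge1$ from \eqref{easy}.

Conversely, suppose that (i) and (ii) hold. As $\theta$ is not affine, $1\ll\eta\ll H^{1+\ve}$. For $H^{-\tau}\le r\le\eta$, Lemma~\ref{covnum} gives
$$
N_H(\eta)/N_H(r)\gg N_T(\eta)/N_T(r)\ge H^{-\ve}(\eta/r)^s .
$$
With \eqref{easy} this yields $D(H,r)\gg H^{-3\ve}(H/r)^s$ for $H^{-\tau}\le r\le1$. So every admissible $s$ is at most $s_0$, and $s^*=\min\{1,s_0\}$.
\end{proof}

\section{The measure theory}

For Theorem~\ref{T3} the exponent $1/l$ and the logarithms in Corollary~\ref{content} must be kept out of the main term. This is done in the following estimate.

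\begin{prop}\label{block}
Let $0<s\le1$ and $\tau\le\tau'$, where $s(\tau+1)\ge n+1$. Suppose that $\theta$ is not affine, or that $\tau>\max\{\omega_0,\omega_\theta\}$. Then there is $c>0$ with the following property. Let $Q_0\subset U$ be a dyadic cube, let $H\ge H_0(Q_0)$ and let $H^{-\tau'}\le\delta\le H^{-\tau}$. Let $E$ be the set of $\vx\in Q_0$ such that $|F_a(\vx)|<\delta$ for some $a\in\Z^{n+1}$ with $|\va|\le H$ and $F_a\ne0$. Then
$$
\cC^s(E)\ll\Delta\,|Q_0|_m+H^{-c},\qquad\text{where }\ \Delta:=H^{n+1}(\delta/H)^s .
$$
The implied constant is independent of $Q_0$.
\end{prop}

\subsection{Proof of Theorem~\ref{T3} modulo Proposition~\ref{block}}

For (a), let $H$ run through the powers of $2$ and put $\delta:=\psi(H/2)$. By monotonicity, $\Sigma<\infty$ means that $\sum_H\Delta<\infty$. In particular $\delta\le H^{-\tau}$ for large $H$, where $\tau=(n+1)/s-1$. If $\theta$ is affine, the hypothesis on $\tau_\psi$ allows us to increase $\tau$, if necessary, so that also $\tau>\max\{\omega_0,\omega_\theta\}$. Replacing $\delta$ by $\max\{\delta,H^{-\tau-1}\}$ preserves the convergence. Now sum the bound of Proposition~\ref{block}, with $Q_0=U$, over $H$.

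For (b) we use Theorem~3 and Proposition~3 of \cite{BBV}, with equal weights. They give the conclusion of (b) for every $C^2$ function $\theta$, provided that on each patch there are constants $\kappa,\kappa'\in(0,1)$ such that
\begin{equation}\label{nice}
\limsup_{H\to\infty}\big|\{\vx\in B:\ \|\va\cdot\vf(\vx)\|<\kappa H^{-n}\text{ for some }\va\in\Z^n,\ 0<|\va|\le H\}\big|_m\le\kappa'|B|_m
\end{equation}
for all balls $B\subset U$. Since $\omega_0<n$, Proposition~\ref{block} applies with $\theta\equiv0$, $s=1$, $\tau=n$, $\tau'=n+1$ and $\delta=\kappa H^{-n}$. For dyadic cubes $B$, it bounds the left side of \eqref{nice} by $O(\kappa|B|_m)$. The same bound for balls follows by approximation with finite unions of cubes. Taking $\kappa$ small gives \eqref{nice}. \qed

\subsection{Proof of Proposition~\ref{block}}

Note that $\Delta\le1$ and $\delta\le1$. For a solution $(\vx,a)$ choose a dyadic $\eta$ with $\eta\le\nv{F_a}\le2\eta$. Then $\eta\ll H$. As in \cite{Be,BKM,BBV}, large gradients are treated separately. We distinguish three cases:

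\medskip

\textbf{Case A}\quad $|\nabla F_a(\vx)|\ge H^{3/4}$;

\textbf{Case B}\quad $|\nabla F_a(\vx)|<H^{3/4}$ and $\eta\ge H^{7/8}$;

\textbf{Case C}\quad $\eta<H^{7/8}$.

\subsubsection{Establishing Case A}

Consider the solutions with $|\nabla F_a(\vx)|\asymp\beta H$, where $\beta$ is dyadic and $H^{-1/4}\ll\beta\ll1$. Let $r_0$ be the side of $Q_0$. Divide $Q_0$ into cubes $Q$ of side $R=c_1\beta r_0$, where $c_1$ is a small dyadic constant.

The second derivatives of $F_a$ are $O(H)$. So if there is a solution in $Q$, then $|\nabla F_a|\ll\beta H$ on $Q$ and one partial derivative has modulus $\gg\beta H$ on $Q$. The solutions in $Q$ for this $a$ therefore lie within $O(\delta/(\beta H))$ of a Lipschitz graph. Their content is $O(R^{m-1}(\delta/(\beta H))^s)$.

At the centre of $Q$ we have $|\partial_1F_a|\ll\beta H$ and $|F_a|\ll\beta HR$, and $\beta HR\ge1$ for large $H$. Choosing $a_2,\dots,a_n$, then $a_1$ and then $a_0$, we find $O(H^{n+1}\beta^2R)$ possible points $a$. Summing over the $(r_0/R)^m$ cubes gives $O(\beta^{2-s}\Delta|Q_0|_m)$. The sum over $\beta$ is $O(\Delta|Q_0|_m)$.

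\subsubsection{Establishing Case B}

Fix $\eta$ and the type $\vr$ of $F_a$ at $\vx$. At $r=H^{-1/8}$ the left side of \eqref{type} is $O(\eta r^2)$, while $\phi(r)\ge\eta\,r\,r_2^{l-1}$. Hence $r_2^{l-1}\ll H^{-1/8}$. Choose a dyadic $R\asymp H^{-1/(8l)}$. For large $H$, the number $j$ of indices with $r_i\le R$ is then at least $2$. Write
$$
t:=\phi(R)=\eta R^j\Pi,\qquad\text{where}\quad\Pi:=\prod_{i>j}r_i\le1 .
$$
Then $1\le\eta R^l\le t\le\eta R^2$.

Let $Q\subset U$ be a dyadic cube with side $R$ and centre $\vx_Q$. By Taylor's formula, the functions having such a solution in $Q$ satisfy $|F_a(\vx_Q)|\ll t$ and $|\partial_1F_a(\vx_Q)|\ll t/R$. So they are controlled by a body
$$
K=\{a:\ |\va|\le2H,\ |L_a(\vx_Q)|\le Ct,\ |\partial_1L_a(\vx_Q)|\le Ct/R\},\qquad\#K\ll H^{n-1}t^2/R .
$$
Apply Proposition~\ref{cover} with $M=\#K$. By \eqref{prod} we have $r_1\cdots r_j\asymp\delta/(\eta\Pi)$. Hence each set $E'$ satisfies
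$$
\big(R^{-m}\cC^s(E')\big)^j\ll\frac{H^{n-1}t^2}{R^{j+1}}\Big(\frac\delta{\eta\Pi}\Big)^s
=H^{n-1}\,\frac tR\,\eta\,\Pi^{1-s}\Big(\frac\delta\eta\Big)^s\le R\,H^{n-1}\eta^{2-s}\delta^s\ll R\Delta .
$$
Thus $\cC^s(E')\ll R^{m+1/l}$. Summing over the sets $E'$, the $R^{-m}$ cubes, the types and $\eta$ gives $R^{1/l}\log^{O(1)}H\ll H^{-c}$.

\subsubsection{Establishing Case C}

We apply Corollary~\ref{content} to $\cF(H,\eta)$, with $K=4K(H,\eta)$ and $M=\#K\ll N_H(\eta)$. It suffices to bound $N_H(\eta)(\delta/\eta)^s$ by a fixed negative power of $H$. If $\eta\gg1$, then \eqref{easy} gives
$$
N_H(\eta)(\delta/\eta)^s\ll\Delta(\eta/H)^{2-s}\le H^{-1/8}.
$$
This covers every $\eta$ when $\theta$ is not affine.

Otherwise choose $w$ with $\max\{\omega_0,\omega_\theta\}<w<\tau$. Since $F_a\ne0$, we have $\eta\gg H^{-w}$. For $\eta=H^{-y}\le1$, Lemma~\ref{count} and the inequality $s\ge(n+1)/(\tau+1)$ give $N_H(\eta)(\delta/\eta)^s\ll H^{(n+1)z}$, where
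$$
z=\frac{w-y}{w+1}-\frac{\tau-y}{\tau+1}=-(1+y)\Big(\frac1{w+1}-\frac1{\tau+1}\Big).
$$
This is negative and bounded away from zero. In either case there are $O(\log H)$ values of $\eta$. The proof of Proposition~\ref{block} is complete. \qed

\section{The limits of inheritance}

It remains to prove Theorem~\ref{T4}. Given $\tau>2$, let $\alpha\in(0,1)$ have convergents $p_k/q_k$ and $(k+1)$-st partial quotient $\lceil q_k^{\tau-1}\rceil$. Then
\begin{equation}\label{alpha}
q_{k+1}\sim q_k^\tau,\qquad q_k\alpha-p_k\sim(-1)^kq_k^{-\tau},\qquad\liminf_{q\to\infty}q^\tau\|q\alpha\|=1 .
\end{equation}

\subsection{Proof of Theorem~\ref{T4}(a)}

On the line $\{(x,\alpha x)\}$ we have $L_a=a_0+(a_1+a_2\alpha)x$, so $\omega_0=\tau$. Let $\cM$ and $\cM'$ be the segments $0<x<1$ and $2<x<3$. The points $a=(0,-p_k,q_k)$ show that $\cW_\cM(\tau)=\cM$.

By \eqref{alpha}, only finitely many $a$ with $a_0=0$ give solutions on $\cM'$. Any other solution with $|\va|\asymp H$ large has $|a_1+a_2\alpha|\asymp|a_0|\asymp\eta$ for some dyadic $\eta$ with $1\le\eta\ll H$. There are $O(H\eta^2)$ such $a$, and each gives an interval of length $O(H^{-\tau}/\eta)$. For $s\le1$, the sum of the $s$-th powers of these lengths over all $\eta$ is $O(H^{3-s(\tau+1)})$. Hence $\dim\cW_{\cM'}(\tau)\le3/(\tau+1)$. \qed

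\subsection{Proof of Theorem~\ref{T4}(b)}

Take $\tau=3$ in \eqref{alpha}. Since the harmonic series diverges, there are $x_j\in[0,1]$ such that every $x\in[0,1]$ satisfies $|x-x_j|\le1/(2j)$ for infinitely many $j$. By nested intervals we can choose $\xi_0,\xi_1\in(0,1)$, a rapidly increasing sequence $H_j$ of denominators $q_k$ with $k$ even, and integers $u_j,v_j,w_j$ such that
\begin{equation}\label{xi}
\big|H_j^3\,(H_j\xi_0-u_j,\ H_j\xi_1-v_j,\ H_j\alpha-w_j)-(x_j^2,\,-2x_j,\,1)\big|\le4^{-j}.
\end{equation}
Indeed, the condition on the last coordinate holds for all large even $k$. Each of the other two conditions defines closed intervals spaced $1/H_j$ apart. Put
$$
\cL:=\{(x,y,\xi_0+\xi_1x+\alpha y):x,y\in\R\},
$$
and let $\cM\subset\cL$ be the arc $y=x^2$, $0<x<1$.

Define $\psi(t):=j^{-2}H_j^{-3}$ for $H_{j-1}<t\le H_j$, with $H_0:=0$. Then $\sum t^2\psi(t)\le\sum j^{-2}<\infty$. For large $j$, the point $a=(-u_j,-v_j,-w_j,H_j)$ has $|\va|=H_j$. By \eqref{xi}, on $\cM$ it satisfies
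$$
H_j^3L_a=(x-x_j)^2+O(4^{-j}).
$$
By the choice of the $x_j$, it follows that $\cW_\cM(\psi)=\cM$.

Now let $\psi$ be any non-increasing function with $\sum t^2\psi(t)<\infty$, and fix a bounded part of $\cL$. With $q:=a_3$ we have
$$
L_a=(a_0+q\xi_0)+(a_1+q\xi_1)x+(a_2+q\alpha)y .
$$
Let $\eta(a)$ be the largest modulus of these three coefficients. For $H/2<|\va|\le H$, the set where $|L_a|<\psi(|\va|)$ has area $O(\psi(H/2)/\eta(a))$. It is empty unless $\eta(a)\ll H$. By the Borel--Cantelli lemma, it suffices to show that the sum of $1/\eta(a)$ over these $a$ is $O(H^3)$.

For $\eta\ge1/4$ there are $O(H\eta^3)$ points with $\eta(a)\asymp\eta$. Together they contribute $O(H^3)$. If $\eta(a)<1/4$, then $a$ is determined by $q$, and we have $H\ll|q|\le H$ and $\eta(a)\ge\|q\alpha\|$. So we must bound the sum of $\|q\alpha\|^{-1}$ over $H\ll q\le H$. Let $q_k\le H<q_{k+1}$.

The points $q\alpha$ with $0\le q\le H$ are $1/(2q_{k+1})$-separated modulo $1$. So the sum is $O(q_{k+1}\log H)$, which is enough if $q_{k+1}\le H^2$. Suppose that $q_{k+1}>H^2$. If $q_k\nmid q$, then $\|q\alpha\|\ge1/(2H)$, and these $q$ contribute $O(H^2)$. If $q=iq_k$, then $i\asymp H/q_k$ and $\|q\alpha\|=i\|q_k\alpha\|$. These $q$ contribute $O(q_{k+1})=O(H^3)$. Hence $\cW_\cL(\psi)$ is null. \qed

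\end{document}
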